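\documentclass[12pt,twoside,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Claim}[equation]{Claim}
\numberwithin{equation}{section}

\title[Topological finiteness of flows with cylindrical singularities]{Topological finiteness of mean curvature flows with cylindrical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

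\begin{document}

\begin{abstract}
We prove that a compact mean curvature flow in $\IR^4$ with multiplicity-one cylindrical singularities changes the prime decomposition of its time-slices only finitely often, up to spheres and summands $\IS^1\times\IS^2$.
In a compact family of such flows only finitely many prime $3$-manifolds occur.
Behind this is a statement in all dimensions: there are Morse resolutions in which all but a bounded number of the surgeries of lowest index are trivial.
For mean-convex flows we obtain scale-invariant estimates, including a bound on the simplicial volume of every regular time-slice.
\end{abstract}

\maketitle

\section{Introduction}

Can a mean curvature flow with cylindrical singularities change its topology infinitely often?
The expected answer is no: Colding--Minicozzi~\cite[Conjecture~1.6]{CMSingular} conjectured that the singular set has finitely many components.
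Daniels-Holgate--Hershkovits--Sz\'ekelyhidi~\cite{DHS} show that the singular set becomes finite after a perturbation of the initial data, and Fang--Han--Wang~\cite{FHW} show that a mean-convex flow has finitely many singular times if all its singularities are spheres or necks.
For a given flow whose cylinders have two or more Euclidean directions, the conjecture is known only under additional hypotheses on the singular set, as in~\cite{Zeng}.
It is open even for mean-convex flows in $\IR^4$.

Bamler--Schulze--Wang~\cite{BSW} describe the change between two regular times by finitely many surgeries, which they read off from a Morse resolution of the spacetime track.
Their construction gives no control on these surgeries as the resolution approaches the flow.
For surfaces, the genus limits what can happen.
In $\IR^4$, however, a singularity modeled on $\IR^2\times\IS^1$ performs a Dehn surgery, which can make a $3$-manifold more complicated.
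So it was conceivable that a single flow passes through infinitely many hyperbolic manifolds, or through manifolds of unbounded simplicial volume.

We rule this out.
In every dimension, only a bounded number of the surgeries of lowest index need to be nontrivial.
In $\IR^4$ it follows that the prime summands other than $\IS^1\times\IS^2$ change at finitely many times.
For mean-convex flows these summands belong to a finite list that depends only on bounds for the initial geometry, and in all dimensions the simplicial volume obeys the estimate that one would get from a curvature bound $|A|\leq C/\sqrt t$.
These a priori bounds are not formal consequences of the conjecture above, which concerns one flow at a time.
We do not prove that conjecture.
In particular, our results leave open whether spheres and summands $\IS^1\times\IS^2$ can appear and disappear infinitely often.

The idea of the proof is the following.
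Near a cylindrical singular point, the axis of every blow-up limit is contained in the axis of the tangent flow.
As a result, the negative Hessian directions found in~\cite{BSW} can be taken from one fixed subspace, and the resolved time function has the form $W(y)-|\zeta|^2$ on a box whose size does not depend on the resolution.
A critical point of lowest index is a local minimum of $W$, at which a hole opens in the sheet $\{W\geq t\}$.
If the sheet has a hole already, then an arc leading to it lifts to a disk that bounds the attaching sphere.
So only the first hole in each box matters.

Our analytic input consists of the classification of ancient flows and the mean-convex neighborhood theorem of Bamler--Lai~\cite{BamlerLai}, together with the rigidity and stability of cylinders~\cite{CIM,CMUniqueness,BamlerLaiODI}.
The passage through the scales in Lemma~\ref{Lem_axis} follows the approach to mean-convex neighborhoods in~\cite{BamlerLai}, and the smoothing is that of~\cite{BSW}.
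Maximizing the arrival function over normal disks goes back to~\cite{CMRegularity} and is also central to~\cite{FHW}.
The estimate of the simplicial volume adapts covering arguments from~\cite{Gromov,BBBMP,Alpert}.

\section{Statement of the results}

Throughout, $n\geq3$ and $2\leq k\leq n-1$, and our conventions for Brakke flows are those of~\cite{BamlerLai}.
A singular point has \emph{type $j$} if it has a multiplicity-one tangent flow $\IR^j\times\IS^{n-j}$.
We call an $n$-dimensional, unit-regular, integral Brakke flow $\MM$ in $\IR^{n+1}\times[0,T]$ \emph{$k$-admissible} if its support is compact, the times $0$ and $T$ are regular, and every singular point has type at most $k$.
The slice at time $T$ may be empty.
A regular slice $M_t$ bounds a unique compact domain and is oriented as its boundary.
A family of $k$-admissible flows is \emph{compact} if every sequence in it has a subsequence that converges to a member of the family, in the Brakke sense and smoothly near the times $0$ and $T$.

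Let $\UU$ be an open neighborhood of $\MM^{\sing}$.
A \emph{Morse resolution in $\UU$} is a smooth hypersurface $\XX\subset\IR^{n+1}\times[0,T]$ that coincides with $\spt\MM$ outside $\UU$ and on which time restricts to a Morse function $\tau$.
We also require that the critical points of $\tau$ lie in $\UU$, have distinct values and have index at least $n-k+1$.
Such resolutions exist by~\cite[Theorem~2.1]{BSW}.

A critical point of index $n-k+1$ changes the level of $\tau$ by surgery on a framed $(n-k)$-sphere.
We call it \emph{trivial} if this sphere bounds an embedded disk in a level just below the critical one, such that the framing is given by the inward normal of the disk and a framing of the disk.
The effect of such a surgery is a connected sum with $\IS^{k-1}\times\IS^{n-k+1}$.

\begin{Theorem}[Finiteness of nontrivial surgeries]\label{Thm_main}
For every $k$-admissible flow $\MM$ there is an $N<\infty$ with the following property.
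In every neighborhood of $\MM^{\sing}$ there is a Morse resolution for which at most $N$ of the critical points of index $n-k+1$ are nontrivial.
The same $N$ can be used for all flows in a compact family.
\end{Theorem}

The conclusion is strongest for $k=2$.
This covers every flow in $\IR^4$ with cylindrical singularities and, by~\cite[Theorem~1.17]{CHN}, every $3$-convex flow in $\IR^{n+1}$.
Let us call two closed oriented $n$-manifolds \emph{stably diffeomorphic} if the connected sums of their components become diffeomorphic, preserving orientation, after adding some number of summands $\IS^1\times\IS^{n-1}$ to each.
Here the empty sum is $\IS^n$.
For $n=3$ this means that the two manifolds have the same prime summands other than $\IS^1\times\IS^2$, counted with multiplicity~\cite{Milnor}.

\begin{Corollary}\label{Cor_stable}
For every $2$-admissible flow there are finitely many singular times such that any two regular slices not separated by one of these times are stably diffeomorphic.
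The number of these times is bounded on compact families.
\end{Corollary}

In $\IR^4$ we can also bound the manifolds that occur.

\begin{Theorem}[Finiteness of prime summands]\label{Thm_prime}
Let $\FF$ be a compact family of $2$-admissible flows in $\IR^4$.
Then the regular slices of all flows in $\FF$ represent only finitely many stable diffeomorphism classes.

In particular, for every $\Lambda$ there are only finitely many such classes among the regular slices of all flows that start from the boundary of a smooth mean-convex domain in $B(0,\Lambda)\subset\IR^4$ with normal injectivity radius at least $\Lambda^{-1}$.
\end{Theorem}

\medskip

For mean-convex flows there are explicit bounds in all dimensions.
Recall that a compact domain with $H>0$ is \emph{$\alpha$-noncollapsed} if each boundary point is touched from both sides by balls of radius $\alpha/H$.
This always holds for some $\alpha>0$.
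The level set flow of such a domain is $(n-1)$-admissible once $T$ exceeds the extinction time~\cite{WhiteSubsequent,HK}.
We write $\|M\|$ for the simplicial volume of $M$.

\begin{Theorem}\label{Thm_mean_convex}
Let $K_t$ be the level set flow of a smooth compact $\alpha$-noncollapsed domain in $\IR^{n+1}$, and let $M_t=\partial K_t$.
There is a $C=C(n,\alpha)$ such that the following holds for every $t>0$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item if $t$ is regular, then $\|M_t\|\leq C\,t^{-n/2}\,\HH^n(M_t)$;
\item there is a set of at most $C\,t^{-n/2}\,\HH^n(M_0)$ times such that for any regular times $t\leq t_1<t_2$ not separated by this set the map
\[
 \pi_1(\IR^{n+1}\setminus K_{t_1})\longrightarrow\pi_1(\IR^{n+1}\setminus K_{t_2})
\]
is an isomorphism and, if $n=3$, the slices $M_{t_1}$ and $M_{t_2}$ are stably diffeomorphic.
\end{enumerate}
\end{Theorem}

The map in (b) is always surjective; see~\cite{WhiteTopological}.
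The proof of (a) also shows that the simplicial volume stays bounded along every $k$-admissible flow, whether or not it is mean-convex.

\section{Proof}

For a linear subspace $V\subset\IR^{n+1}$ with $\dim V\leq n-1$, let $\CC_V$ be the multiplicity-one shrinking cylinder with axis $V$ that becomes extinct at time $0$.
Its Gaussian density is strictly increasing in $\dim V$.
A \emph{model with axis $V$} is an ancient, unit-regular, integral Brakke flow whose tangent flow at $-\infty$ is $\CC_V$.
We will use the following known results.

\begin{enumerate}[label=\textup{(\Alph*)},leftmargin=*]
\item\label{In_models} \emph{Classification}~\cite[Theorem~1.2]{BamlerLai}.
A model is smooth, convex and noncollapsed until it becomes extinct, and it is invariant under the rotations that fix some translate of its axis.
It is a round cylinder, a translating soliton, or the product of a compact ancient oval with a Euclidean factor.
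By the strong maximum principle, the kernel of its second fundamental form consists of the directions in which it splits, and these lie in the axis.
Its support is the graph of a concave function on $\IR^{n+1}$; see~\cite[Proposition~3.2]{BLL}.

\item\label{In_necks} \emph{Rigidity and stability}~\cite{CIM,CMUniqueness}, as stated in the introduction of~\cite{BamlerLaiODI}.
Say that a flow has an $(l,\delta)$-neck at scale $b$ if its slice at time $-b^2$, rescaled by $b^{-1}$, is $\delta$-close on $B(0,\delta^{-1})$ to the time $-1$ slice of some $\CC_L$ with $\dim L=l$.
For small $\delta$, a shrinker with such a neck is a round cylinder.
Moreover, for every $\eps>0$ there is a $\delta>0$ such that a flow with $(l,\delta)$-necks at two scales has $(l,\eps)$-necks, with a common $L$, at these and all intermediate scales.

\item\label{In_graph} \emph{Mean-convex neighborhoods}~\cite[Theorem~1.15]{BamlerLai}.
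Let $\MM^i\to\MM$ be unit-regular, integral Brakke flows on a common time interval.
Suppose that $\MM$ has the tangent flow $\CC_V$ at a point $P=(p,t_0)$, where $t_0$ is an interior time.
Then there are a ball $B\ni p$ and an open interval $J\ni t_0$ such that, for large $i$, the set $\spt\MM^i\cap(B\times J)$ is the graph of a continuous function $u_i:B\to J$.
At regular points $u_i$ is smooth and $|\nabla u_i|=|H|^{-1}$, and the singular points on the graph have type at most $\dim V$.
The same holds for $\MM$ with a function $u$, and $u_i\to u$ locally uniformly because the supports converge.
\end{enumerate}

The first two lemmas concern the situation of~\ref{In_graph}.
They do not require compact support, and the sequence $\MM^i$ may be constant.

\begin{Lemma}\label{Lem_axis}
Let $X_i\in\spt\MM^i$ converge to $P$, and let $a_i\to0$.
Then a subsequence of $a_i^{-1}(\MM^i-X_i)$ converges to a static multiplicity-one plane or to a model whose axis is contained in $V$.
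Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item if the $X_i$ are singular of type $\dim V$, then the limit is $\CC_V$;
\item if the $X_i$ are regular, then $|H|(X_i)\to\infty$, and for $a_i=|H|^{-1}(X_i)$ the limit is a model that is regular at the origin.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\MM^i_b:=b^{-1}(\MM^i-X_i)$.
The localized monotonicity formula provides the area bounds needed for taking limits, and we pass to subsequences without comment.
By a diagonal argument there are scales $b_i$ with $b_i/a_i\to\infty$ and $\MM^i_{b_i}\to\CC_V$.
So it suffices to show the following by induction on $l=\dim L$: if $b_i/a_i\to\infty$ and $\MM^i_{b_i}\to\CC_L$, then $\MM^i_{a_i}$ subconverges to a plane or to a model with axis contained in $L$.

Fix $\delta>0$ such that the rigidity in~\ref{In_necks} applies to $(l,2\delta)$-necks.
Let $c_i$ be the infimum of all $c\in[a_i,b_i]$ for which $\MM^i-X_i$ has an $(l,\delta)$-neck at every scale in $[c,b_i]$.
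Then $b_i/c_i\to\infty$.
Let $\NN$ be a limit of $\MM^i_{c_i}$.
Any tangent flow of $\NN$ at $-\infty$ has an $(l,2\delta)$-neck and is therefore a cylinder.
It is also a limit of $\MM^i_{d_i}$ for suitable $d_i\in[c_i,b_i]$, so stability between the scales $d_i$ and $b_i$ shows that its axis is $L$.
Thus $\NN$ is a model with axis $L$.

If $c_i/a_i$ is bounded, then we are done.
So assume that $c_i/a_i\to\infty$.
Then $\NN\neq\CC_L$, because otherwise the necks would persist down to the scale $c_i/2$.
The origin lies in the support of $\NN$.
If it is a regular point, then $\MM^i_{c_i}$ converges smoothly near it and $\MM^i_{a_i}$ converges to a plane.
If it is singular, then by~\ref{In_models} the flow $\NN$ is the product of an oval with a subspace $L'$, and by~\cite{Huisken} its tangent flow at the origin is $\CC_{L'}$.
We have $L'\subset L$ by~\ref{In_models}, and $L'\neq L$ by the monotonicity formula.
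Choose $b_i'\leq c_i$ with $b_i'/a_i\to\infty$ and $\MM^i_{b_i'}\to\CC_{L'}$, and apply the induction hypothesis.
For $l=0$ this last case cannot occur.

In (a), the density of the limit at the origin is at least that of $\CC_V$, while its density at $-\infty$ is at most that of $\CC_V$.
So the limit is self-similar and equals $\CC_V$.

For (b), let $\varrho_i$ be the supremum of all $\varrho$ such that $\MM^i$ is regular and satisfies $|A|\leq\varrho^{-1}$ in the two-sided parabolic $\varrho$-ball around $X_i$.
Then $\varrho_i\to0$.
By the local regularity theorem, the limit of $\MM^i_{\varrho_i}$ is not a plane.
So it is a model with bounded curvature near the origin.
The origin is therefore regular and has positive mean curvature, which means that $\varrho_i|H|(X_i)$ subconverges to a positive number.
This proves (b).
\end{proof}

If $X_i=(x_i,u_i(x_i))$ and the limit is a model with arrival function $u_\infty$, then
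\begin{equation}\label{eq_rescale}
 \hat u_i(w):=a_i^{-2}\big(u_i(x_i+a_iw)-u_i(x_i)\big)\longrightarrow u_\infty(w)
\end{equation}
locally uniformly.
Indeed, the graphs converge locally in the Hausdorff sense, and the functions are continuous and vanish at the origin.
The convergence is smooth near regular points of the limit.

We say that a function $f$ is \emph{$V$-peaked} at a point $x$ if
\[
 \nabla f(x)\notin V\qquad\text{or}\qquad D^2f(x)\big|_{V^\perp}\ \text{is negative definite}.
\]
So on each translate of $V^\perp$, the only critical points of a $V$-peaked function are nondegenerate local maxima.
On a compact set this condition is open in $C^2$.

Fix a smooth, radial, compactly supported kernel $\chi\geq0$ of integral one that is positive on the unit ball, and let $\chi_\eps$ be its rescaling to scale $\eps$.
Set $u_{i,\eps}:=\chi_\eps*u_i$ and $u_{i,0}:=u_i$.

\begin{Lemma}\label{Lem_peaked}
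There are a ball $B'\subset B$ around $p$ and an $\eps_0>0$ such that for all large $i$ the following holds.
The function $u_i$ is $V$-peaked at all regular points of $B'$, and $u_{i,\eps}$ is $V$-peaked on $B'$ for $0<\eps\leq\eps_0$.
\end{Lemma}

\begin{proof}
Otherwise, along a subsequence, there are $x_i\to p$, numbers $0\leq\eps_i\to0$ and unit vectors $v_i\to v$ in $V^\perp$ such that
\begin{equation}\label{eq_bad}
 \nabla u_{i,\eps_i}(x_i)\in V,\qquad D^2u_{i,\eps_i}(x_i)(v_i,v_i)\geq0,
\end{equation}
where $x_i$ is regular if $\eps_i=0$.
Let $a_i:=\max\{\eps_i,|\nabla u_i|(x_i)\}$, with $|\nabla u_i|:=0$ at singular points.
Then $a_i>0$, and $a_i\to0$ by Lemma~\ref{Lem_axis}(b).
Rescale by $a_i^{-1}$ around $(x_i,u_i(x_i))$.
In each rescaled flow the origin is singular or satisfies $|H|\geq1$, so the limit is not a plane.
By Lemma~\ref{Lem_axis}, it is a model with axis $V'\subset V$.
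In particular, $v\perp V'$.
We may assume that $\sigma_i:=\eps_i/a_i\to\sigma\in[0,1]$.

Suppose first that $\sigma=0$.
By Lemma~\ref{Lem_axis}(b), the convergence in~\eqref{eq_rescale} is smooth near the origin.
So~\eqref{eq_bad} gives $0\neq\nabla u_\infty(0)\in V$ and $D^2u_\infty(0)(v,v)\geq0$.
The first property shows that $v$ is tangent to the level set, whence $D^2u_\infty(0)(v,v)=-A(v,v)/H$.
This is negative by~\ref{In_models}, because $v\notin V'$, and we have a contradiction.

Suppose now that $\sigma>0$.
Then $\chi_{\sigma_i}*\hat u_i\to\chi_\sigma*u_\infty$ smoothly, so
\[
 D^2(\chi_\sigma*u_\infty)(0)(v,v)\geq0.
\]
Since $u_\infty$ is concave, it follows that $D^2u_\infty(v,v)=0$ at all regular points near the origin.
Let $\rho$ be the distance to the translate of $V'$ about which the model is rotationally symmetric.
At a regular point with $\rho>0$, split $v$ into a radial part $v_\rho$ and an angular part $v_\theta$.
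Then
\[
 D^2u_\infty(v,v)=\partial_\rho^2u_\infty\,|v_\rho|^2-\frac{A(v_\theta,v_\theta)}{H}.
\]
The first term is nonpositive, and $A(v_\theta,v_\theta)>0$ unless $v_\theta=0$.
Since $\dim(V')^\perp\geq2$, we have $v_\theta\neq0$ at almost every point.
This is again a contradiction.
\end{proof}

We will use the resolutions constructed in the proof of~\cite[Theorem~2.1]{BSW}.
There, the arrival function $u$ is replaced by $\chi_\eps*u$ on a neighborhood of the singular set, and the two are interpolated on a compact collar of regular points inside $\UU$.
As $\eps\to0$, the result converges to $u$ uniformly, and in $C^2$ outside that neighborhood.
A final $C^2$-small perturbation produces a Morse function $f$, whose graph is the resolution.

We say that a statement holds for \emph{fine} resolutions if it holds whenever $\UU$, then $\eps$, and then the perturbation are chosen small enough.
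Finitely many such statements can be arranged simultaneously.
By openness, the conclusion of Lemma~\ref{Lem_peaked} passes to fine resolutions of $\MM^i$: the function $f$ is $V$-peaked on any given compact subset of $B'$.

From now on let $m:=n-k$ and $\eta:=10^{-5}/n$.
Given a point $p$ and a $k$-dimensional subspace $V$, we write points as $p+y+z$ with $y\in V$ and $z\in V^\perp$.
The \emph{box} with center $p$, axis $V$ and size $r$ is $Q=\{|y|\leq3r,\ |z|\leq3r\}$, and its \emph{fibers} are the subsets on which $y$ is constant.
A smooth function $f$ on $Q$ is \emph{standard at time $t_0$} if it is $V$-peaked and
\begin{equation}\label{eq_standard}
 \Big|f-t_0+\frac{|z|^2}{2m}\Big|\leq\eta r^2.
\end{equation}

\begin{Lemma}\label{Lem_box}
Let $f$ be standard at time $t_0$ on $Q$, and set $t_*:=t_0-2\eta r^2$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The set $\{f\geq t_*\}$ is contained in $\{|z|\leq r/100\}$.
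There are a smooth function $W(y)>t_*$ and a diffeomorphism, preserving $y$, from this set onto $\{(y,\zeta):W(y)-|\zeta|^2\geq t_*\}$, where $\zeta\in\IR^{m+1}$, under which
\[
 f=W(y)-|\zeta|^2.
\]
\item Let $q$ be a nondegenerate critical point of $f$ of index $m+1$, and let $q'$ be a critical point with $t_*\leq f(q')<f(q)$.
Then $q$ is trivial.
The corresponding disk can be chosen in $\{|z|\leq r/100\}$, over the segment from $y(q)$ to $y(q')$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The inclusion in (a) follows from~\eqref{eq_standard}.
The same bound gives $f>t_0-r^2/m$ on $\{|z|\leq r/100\}$ and $f<t_0-4r^2/m$ on $\{|z|=3r\}$.
Fix a fiber, and choose a regular value of $f$ on it between these two numbers.
The component of the corresponding superlevel set that contains $\{|z|\leq r/100\}$ is a compact connected manifold, on which all critical points are nondegenerate local maxima.
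So it contains exactly one critical point $z(y)$.
This point depends smoothly on $y$ by the implicit function theorem.
Let $W(y)$ be its value, so that $W\geq t_0-\eta r^2$.
The Morse lemma with parameters gives the coordinates $\zeta$ near the graph of $z(y)$, and the gradient flow of $f$ within the fibers extends them to $\{f\geq t_*\}$.

In (b), both critical points lie in $\{\zeta=0\}$, and $y(q)$ is a nondegenerate local minimum of $W$.
So for $c$ slightly below $f(q)$, the attaching sphere of $q$ in $\{f=c\}$ is the intersection of this level with the fiber through $q$, framed by the coordinates $y$.
Choose affine coordinates on $V$ in which $y(q)=0$ and $y(q')$ lies on the positive $y_1$-axis, and set $w(s):=W(s,0,\ldots,0)$.
By Sard's theorem we may assume that $c>f(q')$ is a regular value of $w$.
Let $s_1>0$ be the first point with $w(s_1)=c$; it lies before $y(q')$.
Then $w'(s_1)<0$, so
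\[
 \Delta:=\big\{0\leq y_1\leq s_1,\ \ y_2=\ldots=y_k=0,\ \ |\zeta|^2=w(y_1)-c\big\}
\]
is a smooth $(m+1)$-disk in $\{f=c\}$ whose boundary is the attaching sphere.
Along $\Delta$ the forms $df,dy_2,\ldots,dy_k$ are linearly independent.
Hence $dy_2,\ldots,dy_k$ frame $\Delta$ in $\{f=c\}$, while $dy_1$ gives the inward direction along $\partial\Delta$.
\end{proof}

It remains to find boxes that do not depend on the resolution.

\begin{Lemma}\label{Lem_window}
Let $\MM^i\to\MM$ be $k$-admissible flows, and let $t_0\in(0,T)$.
There are an $r>0$, finitely many boxes $Q_a$ of size $r$ with centers $p_a$, and an open interval $I\subset(t_0-2\eta r^2,T)$ containing $t_0$ such that for all large $i$, fine resolutions $\XX$ of $\MM^i$ have the following properties:
\begin{enumerate}[label=\textup{(\alph*)}]
\item inside $Q_a\times I$, the hypersurface $\XX$ coincides with the graph of a function on $Q_a$ that is standard at time $t_0$;
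\item every critical point of index $m+1$ with value in $I$ lies over one of the balls $B(p_a,r)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $S$ be the set of all $p$ such that $(p,t_0)$ is a singular point of $\MM$ of type $k$.
It is compact by~\ref{In_graph}.
Consider $p\in S$, the axis $V$ of its tangent flow, and the ball $B'$ from Lemma~\ref{Lem_peaked}.
We claim that there is an $r_p>0$ such that for all $p'\in S\cap B(p,r_p)$ and $r\leq r_p$, the box with center $p'$, axis $V$ and size $r$ lies in $B'$, and $u$ satisfies~\eqref{eq_standard} on it with $\eta/2$ in place of $\eta$.
Indeed, a sequence of counterexamples would contradict Lemma~\ref{Lem_axis}(a) and~\eqref{eq_rescale}, applied to the constant sequence $\MM$.

Cover $S$ by finitely many balls $B(p,r_p)$, and let $r$ be the smallest of their radii.
Then choose finitely many $p_a\in S$ such that the balls $B(p_a,r)$ cover $S$, and let $Q_a$ be a box around $p_a$ as above.
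If $S$ is empty, we use no boxes.
Since $u_i\to u$ uniformly on each $Q_a$, Lemma~\ref{Lem_peaked} gives (a) for every sufficiently small interval $I$.

The singular points of $\MM$ at time $t_0$ that lie outside the balls $B(p_a,r)$ form a compact set and have type less than $k$.
Cover this set by finitely many balls whose closures lie in balls given by Lemma~\ref{Lem_peaked}.
For small $I$, a critical point of a fine resolution that lies over one of them and has value in $I$ has index at least $m+2$.
Finally, shrink $I$ so that the two families of balls together cover the singular points of $\MM$ at all times in $\ov I$.
By the local regularity theorem, they do the same for $\MM^i$ if $i$ is large.
Since all critical points lie in $\UU$, this proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
It suffices to consider a convergent sequence $\MM^i\to\MM$ of $k$-admissible flows and to find an $N$ that works for all large $i$.
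The constant sequence then gives the first assertion, and the second follows by contradiction.

Cover the singular times of $\MM$ by finitely many intervals $I$ from Lemma~\ref{Lem_window}.
For large $i$, they contain all critical values of a fine resolution of $\MM^i$.
Fix one interval $I$ and one of its boxes $Q_a$.
By Lemma~\ref{Lem_box}(b), all critical points of index $m+1$ in $Q_a\times I$ are trivial, except possibly the one with the smallest value.
So we may take $N$ to be the total number of boxes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_stable}]
A resolution separates spacetime, so its surgeries are compatible with the orientations of the slices.
A critical point of index $n+1$ removes a standard sphere.
A critical point of index $n$ undoes the connected sum of two components or removes a summand $\IS^1\times\IS^{n-1}$, and a trivial critical point of index $n-1$ adds such a summand.
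None of these changes the stable diffeomorphism class.

Given any finite increasing sequence of regular times, apply Theorem~\ref{Thm_main} in a neighborhood that avoids them.
We find that the class changes at most $N$ times along this sequence.
The regular times therefore split into at most $N+1$ consecutive groups on which the class is constant.
As the class is locally constant on the open set of regular times, adjacent groups are separated by a singular time.
\end{proof}

\section{The three-dimensional case}

\begin{proof}[Proof of Theorem~\ref{Thm_prime}]
Here $k=2$ and $m=1$.
If the first assertion fails, then there are flows $\MM^i\to\MM$ in $\FF$ and regular times $t_i\to t_0$ such that no two of the slices $M^i_{t_i}$ are stably diffeomorphic.
The time $t_0$ is singular for $\MM$, since otherwise these slices would converge smoothly.
Apply Lemma~\ref{Lem_window} to the sequence $\MM^1,\MM,\MM^2,\MM,\ldots$, so that its conclusions also hold for $\MM$.

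Almost every time is regular for $\MM$ by~\cite[Theorem~1.2]{CMSingular}.
So we can choose an interval $[s,s']\subset I$ of regular times with $s<s'<t_0$.
For large $i$ these times are regular for $\MM^i$, we have $t_i\in I$ and $t_i>s'$, and $M^i_s\to M_s$ smoothly.
Fix such an $i$ and a fine resolution of $\MM^i$ in a neighborhood that avoids the times $[s,s']\cup\{t_i\}$.
We denote its levels by $Y_c$ and identify its critical points with their positions in $\IR^4$.

Consider the critical points of index $2$ with values in $(s,t_i)$.
Call one of them \emph{leading} if it has distance at least $r$ from all those with smaller value.
The leading points $q_1,\ldots,q_J$ are $r$-separated, so $J$ is bounded independently of $i$.
For each $j$ choose a box $Q_a$ with $q_j\in B(p_a,r)$, and let $F_j$ be its fiber through $q_j$.
By Lemma~\ref{Lem_box}(a), for $s\leq c<\tau(q_j)$ this fiber meets $Y_c$ transversely in a circle, which lies within distance $r/50$ of $q_j$ and is framed by the coordinates $y$.
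In particular, these circles are pairwise disjoint.
For a regular value $c\in[s,t_i]$, let $\hat Y_c$ be the result of surgery on $Y_c$ along the circles $F_j\cap Y_c$ for all $j$ with $\tau(q_j)>c$.

\begin{Claim}\label{Cl_constant}
The stable diffeomorphism class of $\hat Y_c$ does not depend on $c$.
\end{Claim}

\begin{proof}
Between critical values, $Y_c$ and the framed link move by isotopy.
When $c$ crosses $\tau(q_j)$, the level undergoes the surgery along $F_j\cap Y_c$, which has already been carried out in $\hat Y_c$.
So $\hat Y_c$ does not change there.

Let $q$ be any other critical point with value in $(s,t_i)$.
It does not lie on any $F_j$, by Lemma~\ref{Lem_box}(a).
So its surgery takes place away from the link, and $\hat Y_c$ undergoes the same surgery as $Y_c$.
If the index is $3$ or $4$, then the class is unchanged.

If the index is $2$, then $q$ is not leading.
Hence there is a critical point $q'$ of index $2$ with $s<\tau(q')<\tau(q)$ and $|q-q'|<r$.
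Both points lie in a common box, and Lemma~\ref{Lem_box}(b) shows that $q$ is trivial.
Every point of the corresponding disk has distance at most $r/2+r/50$ from $q$ or from $q'$.
On the other hand, a leading point with value above $\tau(q)$ has distance at least $r$ from both.
So the disk misses the link and survives in $\hat Y_c$, and the surgery adds a summand $\IS^1\times\IS^2$.
\end{proof}

We have $\hat Y_{t_i}=M^i_{t_i}$.
So $M^i_{t_i}$ is stably diffeomorphic to the result of surgery on $M^i_s$ along its intersections with the fibers $F_j$.

Now let $i\to\infty$.
After passing to a subsequence, the number $J$ and the chosen boxes do not depend on $i$, and the points $q_j$ converge.
Their limits are $r$-separated, and the arrival function of $\MM$ is at least $s'$ at each of them.
Apply Lemma~\ref{Lem_box}(a) to a fine resolution of $\MM$.
It shows that the limiting fibers meet $M_s$ transversely in disjoint circles.
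Thus the framed links in $M^i_s$ converge smoothly to a framed link in $M_s$, and the results of the surgeries are diffeomorphic for all large $i$.
This contradicts the choice of the slices $M^i_{t_i}$.

For the second assertion, note that the flows in question are extinct before $T=\Lambda^2$ and smooth up to some time $t_\Lambda>0$.
Their slices at time $t_\Lambda$ form a set of embedded hypersurfaces that is precompact in $C^\infty$.
The flows starting from its closure form a compact family, because mean-convex flows depend continuously on the initial slice: the arrival functions converge by the comparison principle, and the area measures converge by one-sided minimization~\cite{WhiteSize}.
\end{proof}

\section{The mean-convex case}

We will use the following consequence of the curvature estimate, the global convergence theorem and the structure theorem for ancient flows of Haslhofer--Kleiner~\cite{HK}.
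Rescale a sequence of $\alpha$-noncollapsed flows around points of their supports at times $t_i$, using scales that are $o(\sqrt{t_i})$.
Then a subsequence converges, with multiplicity one, to a static plane or to a model.
If the rescaled mean curvature at the base points is bounded, then the time-$0$ slices converge locally smoothly.

\begin{proof}[Proof of Theorem~\ref{Thm_mean_convex}\textup{(a)}]
Write $M:=M_t$.
We denote dimensional constants by $C_n$, and we will choose a dimensional constant $L\geq1$ below.
For $s_0>0$ and $y\in M$, set $s(y):=\min\{s_0,|H|^{-1}(y)\}$.

\begin{Claim}\label{Cl_local}
There is a $c=c(n,\alpha,L)>0$ such that for $s_0=c\sqrt t$ the following holds for every $y\in M$ and every ball $B\subset B(y,30Ls(y))$ of radius $R$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the fundamental group of each component of $M\cap B$ has cyclic image in that of $M$;
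\item $\int_{M\cap B}|H|\leq C_nR^{n-1}$.
\end{enumerate}
\end{Claim}

\begin{proof}
Take counterexamples with $c\to0$ and rescale them by $s(y)^{-1}$ around $y$.
The slices subconverge smoothly, with multiplicity one, to a complete connected convex hypersurface.
It is diffeomorphic to $\IR^n$ or to some $\IR^j\times\IS^{n-j}$ with $j\leq n-1$, so it is exhausted by compact connected domains with cyclic fundamental group.
This gives (i) far out in the sequence.
The limit satisfies (ii) because the total mean curvature of convex bodies is monotone under inclusion.
After increasing $C_n$, this bound passes to the sequence for radii bounded away from $0$.
For small radii it follows from the uniform local curvature and area bounds.
\end{proof}

Define on $M$ the function
\[
 \rho(x):=\max_{y\in M}\Big(Ls(y)-\tfrac1{20}|x-y|\Big).
\]
It is $\frac1{20}$-Lipschitz and satisfies $Ls\leq\rho\leq Ls_0$.
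If $y$ realizes the maximum, then $B(x,2\rho(x))\subset B(y,30Ls(y))$, so the claim applies to the ball $B(x,2\rho(x))$.
On this ball we have $Ls\leq\rho\leq2\rho(x)$.
Hence, if $\rho(x)<Ls_0/2$, then $|H|\geq L/(2\rho(x))$ there, and (ii) gives
\begin{equation}\label{eq_thin}
 \HH^n\big(M\cap B(x,2\rho(x))\big)\leq C_nL^{-1}\rho(x)^n.
\end{equation}

Choose a maximal collection of points $x_1,x_2,\ldots\in M$ such that the balls $B(x_j,\rho_j/4)$ are disjoint, where $\rho_j:=\rho(x_j)$.
Then the balls $B(x_j,\rho_j)$ cover $M$.
Each of the balls $B_j:=B(x_j,2\rho_j)$ meets at most $C_n$ of the others, and these have comparable radii.

We now choose spheres $S_j=\partial B(x_j,R_j)$ with $R_j\in(\rho_j,2\rho_j)$, one after the other.
For a set of indices $E$, write $Z_E:=M\cap\bigcap_{l\in E}S_l$.
At step $j$, at most $C_n$ of the sets $Z_E$ with $E\subset\{1,\ldots,j-1\}$ meet $B_j$.
By Sard's theorem and the coarea inequality, we can choose $S_j$ transverse to all of them and such that
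\[
 \HH^{n-|E|-1}(Z_E\cap S_j)\leq C_n\rho_j^{-1}\,\HH^{n-|E|}(Z_E\cap B_j)
 \qquad\text{if }|E|<n.
\]
For $|E|=n$ and $j=\min E$, it follows that
\[
 \#Z_E\leq C_n\rho_j^{-n}\,\HH^n(M\cap B_j).
\]
By~\eqref{eq_thin}, we can fix $L=L(n)$ such that the right-hand side is less than $1$ whenever $\rho_j<Ls_0/2$.
In this case $Z_E$ is empty.
Summing over the remaining sets gives
\begin{equation}\label{eq_points}
 \sum_{|E|=n}\#Z_E\leq C_ns_0^{-n}\,\HH^n(M).
\end{equation}

We conclude with Gromov's amenable reduction lemma and mapping theorem~\cite{Gromov,AlpertKatz}, which give the following.
Color the vertices of a triangulation of a closed oriented $n$-manifold $M$.
Suppose that, for each color, the fundamental group of every component of the graph spanned by the vertices of that color has amenable image in that of $M$.
Then $\|M\|$ is at most the number of $n$-simplices whose vertices have $n+1$ different colors.

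Triangulate $M$ such that all $Z_E$ are subcomplexes, and pass to the barycentric subdivision.
Color each vertex with the smallest $j$ for which it lies in $\ov{B(x_j,R_j)}$.
An edge between two vertices of color $j$ stays in this closed ball, so the amenability hypothesis holds by (i).

An $n$-simplex of the subdivision is a flag $\sigma_0\subset\ldots\subset\sigma_n$ of original simplices.
The sets $E_l:=\{j:\sigma_l\subset S_j\}$ decrease with $l$ and have at most $n$ elements.
If $E_l=E_{l+1}$, then the barycenters of $\sigma_l$ and $\sigma_{l+1}$ have the same color.
So $n+1$ colors can only occur if $|E_l|=n-l$ for all $l$.
In this case $\sigma_0$ is one of the points counted in~\eqref{eq_points}.
Given $\sigma_l$, there are $n-l$ choices for $E_{l+1}$, and then two choices for $\sigma_{l+1}$ in the $(l+1)$-manifold $Z_{E_{l+1}}$.
Therefore
\[
 \|M\|\leq2^nn!\sum_{|E|=n}\#Z_E\leq C(n,\alpha)\,t^{-n/2}\,\HH^n(M).\qedhere
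\]
\end{proof}

For a fixed $k$-admissible flow, Lemma~\ref{Lem_axis} shows in the same way that Claim~\ref{Cl_local} holds at all regular times for one sufficiently small $s_0$.
The rest of the proof is unchanged and gives $\|M_t\|\leq C_ns_0^{-n}\HH^n(M_0)$.

\begin{proof}[Proof of Theorem~\ref{Thm_mean_convex}\textup{(b)}]
Let $k=n-1$, so that $m=1$, and let $u$ be the arrival function on $K_0$.
We first show that there is a $c=c(n,\alpha)>0$ with the following property.
If $(p,t_0)$ is a singular point of type $n-1$ and $r\leq c\sqrt{t_0}$, then there is a box with center $p$ and size $r$ on which fine resolutions are standard at time $t_0$.
Moreover, $0<|\nabla u|\leq r$ on at least half of the ball $B(p,\sqrt\eta\,r/4)$.

Consider counterexamples with $r_i/\sqrt{t_i}\to0$, and rescale them around their singular points, using scales $b_i$ with $r_i/b_i\to0$ and $b_i/\sqrt{t_i}\to0$.
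A subsequence converges to a model whose density at the origin is at least that of $\IR^{n-1}\times\IS^1$.
This is the largest density of a cylinder, so the limit is some $\CC_V$ with $\dim V=n-1$.
We can therefore apply Lemmas~\ref{Lem_axis} and~\ref{Lem_peaked} to the rescaled sequence.
The second lemma shows that, for large $i$, fine resolutions are $V$-peaked on the box with axis $V$ and size $r_i$.
By Lemma~\ref{Lem_axis}(a), the arrival functions at scale $r_i$ converge to $-|z|^2/2$, locally uniformly, and smoothly away from the axis.
This gives~\eqref{eq_standard} and the gradient bound for large $i$, a contradiction.

Now let $r:=c\sqrt{t/2}$.
Among the singular points of type $n-1$ with $u\geq t/2$, choose a maximal collection $p_1,\ldots,p_N$ for which the balls $B(p_a,\sqrt\eta\,r/4)$ are disjoint.
By the coarea formula and Brakke's inequality,
\[
 Nr^n\leq C_n\int_{\{\nabla u\neq0\}}\frac{dx}{|\nabla u|}
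 =C_n\int_0^\infty\!\!\int_{M_s}H^2\,d\HH^n\,ds\leq C_n\HH^n(M_0).
\]
So $N\leq C\,t^{-n/2}\,\HH^n(M_0)$.

A fine resolution is the graph of a function $f$ on $K_0$.
As in the proof of Lemma~\ref{Lem_window}, each of its critical points of index $2$ with value at least $t$ lies in one of the balls $B(p_a,\sqrt\eta\,r)$.
On this ball $f>u(p_a)-2\eta r^2$ by~\eqref{eq_standard}.
So Lemma~\ref{Lem_box}(b) shows that at most $N$ of these critical points are nontrivial.

Passing a critical point of index $j$ attaches a $j$-cell to $\IR^{n+1}\setminus\{f\geq s\}$, up to homotopy.
Since $j\geq2$, this induces a surjection of fundamental groups, which is an isomorphism unless the point has index $2$ and is nontrivial.
Consider the kernel of $\pi_1(\IR^{n+1}\setminus K_0)\to\pi_1(\IR^{n+1}\setminus K_s)$, together with the stable diffeomorphism class of $M_s$ if $n=3$.
These data change at most $N$ times along any finite increasing sequence of regular times $s\geq t$.
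We conclude as in the proof of Corollary~\ref{Cor_stable}.
\end{proof}

\end{document}
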